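\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\def\IC{\mathbb{C}}
\def\IP{\mathbb{P}}
\def\IE{\mathbb{E}}
\def\cB{\mathcal{B}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Bezout's theorem in sublinear time]{Complexity of Bezout's Theorem: a zero of a random system in sublinear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an approximate zero of a random dense system of $n$ complex
polynomial equations, of comparable degrees between $C\log n$ and $D$,
in $n^{O(\log n)}D^{O(1)}$ operations. When the degrees grow faster
than $\log n$ this is $N^{o(1)}$, where $N$ is the size of the input.
The algorithm is deterministic and fails with probability at most
$2^{-n}$. For the accuracy it reaches, the exponent $\log n$ is optimal
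up to a factor $\log\log n$. The proof rests on a homotopy which,
started at any point, ends at a zero that is within a factor
$O(\sqrt{\log n})$ of being the closest one.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Smale's 17th problem \cite{Smale} asks for the cost of finding
one approximate zero of a random system of $n$ complex polynomial
equations. Shub and Smale approached it by Newton's method along a
homotopy \cite{BezIV}, \cite{BezV}. Shub \cite{BezVI} bounded the number
of steps by the length of the path in the condition metric and proposed
to look for good paths. Beltr\'an and Shub \cite{BezVII} showed that very
short ones exist. Algorithms with average cost polynomial in the number
$N$ of coefficients were given in \cite{BP}, \cite{BC} and \cite{L17}.
As $n$ and the largest degree $D$ tend to infinity, the cost was lowered
to $N^{3/2+o(1)}$ in \cite{ABBCS}, and then to $N^{1+o(1)}$ by Lairez
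\cite{L20}, whose bound is $O(n^6D^4N)$; see also \cite{BCL}. This has
been regarded as essentially optimal, since it takes $N$ operations to
read the input.

Our main result, Theorem \ref{Main}, is that the input need not be read.
For comparable degrees of size at least $C\log n$, an approximate zero
can be found in $n^{O(\log n)}D^{O(1)}$ operations, outside a set of
inputs of probability $2^{-n}$. For $n$ equations of degree $n$, for
instance, $N>4^n$ when $n$ is large, and the cost is $n^{O(\log n)}$.
Theorem \ref{Lower} shows that $n^{\Omega(\log n/\log\log n)}$
coefficients are needed to locate a zero as accurately as we do.

The gain comes from the choice of path. Near a coordinate point, few
monomials of a random form have any appreciable effect, so we want a
homotopy whose zero does not wander. We impose the equations one at a
time and always move the zero along a shortest direction. The resulting
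path stays at the right distribution at all times, and its squared
displacements add up rather than its displacements (Theorem
\ref{Local}). It ends at a zero almost as close to the starting point as
any zero is (Theorem \ref{Near}). The unread coefficients are replaced
by simulated ones, which keeps all distributions exact.

Several ingredients are borrowed. The Moore--Penrose inverse was used
for underdetermined systems in \cite{BezIV}, and solving equation by
equation is a standard device \cite{HSW}. Lemma \ref{Sample} is a
one-equation form of the sampling procedure of Beltr\'an and Pardo
\cite{BP}. Lemma \ref{Transport} is symplectic parallel transport
\cite{MS}. Lemma \ref{Union} is a version of Gao's quantum union bound
\cite{Gao}, with a proof in the manner of \cite{OV}. The idea of taking
random numbers from the input is Lairez's \cite{L17}. A different, global
low degree approximation of real random forms is studied in \cite{DL}.

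\section{Definitions and Theorems}

\noindent Let $n\ge2$ and let $H_l$ be the space of complex forms of
degree $l$ in $X_0,\dots,X_n$. We consider systems
$f=(f_1,\dots,f_n)$ with $f_i\in H_{d_i}$, and put
$$d=\min d_i,\qquad D=\max d_i,\qquad N=\sum_i\binom{n+d_i}{n},\qquad
\ell_n=\sum_{m=1}^n\frac1m .$$
Points of $\IP^n$ are represented by unit vectors, $\dist$ is the angle,
and $P_x$ is the orthogonal projection onto $x^\perp$. Primes denote
derivatives in the space variables and $\dagger$ is the Moore--Penrose
inverse. The projective Newton map is
$N_f(x)=x-(f'(x)|_{x^\perp})^{-1}f(x)$. As in \cite{BezVI}, $x$ is an
\emph{approximate zero} with associated zero $\zeta$ if
$\dist(N_f^k(x),\zeta)\le2^{1-2^k}\dist(x,\zeta)$ for all $k\ge1$.

A form $h=\sum_\alpha a_\alpha\binom l\alpha^{1/2}X^\alpha$ is
\emph{Gaussian} if the $a_\alpha$ are independent standard complex
Gaussians, $\IE|a_\alpha|^2=1$. A Gaussian system has independent
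Gaussian equations. The law of $h$ is unitarily invariant and
$\IE\,h(x)\overline{h(y)}=\langle x,y\rangle^l$. For a unit vector $x$,
the value $h(x)$, the linear form $l^{-1/2}h'(x)|_{x^\perp}$, and the
component of $h$ vanishing to second order at $x$ are independent. The
first two are standard Gaussian.

Algorithms work with exact real arithmetic, comparisons and square
roots. They may ask for any $a_\alpha$ of the input at unit cost. A
randomized algorithm may also draw standard Gaussians.

We write $\|h\|_\infty$ for the maximum of $|h|$ on the unit sphere.

\begin{lemma}\label{Sup}
If $h$ is a Gaussian form of degree $l\ge1$ in at most $n+1$ variables,
then with probability at least $1-e^{-s}$,
$$\|h\|_\infty^2\le4\bigl((2n+2)\log(13l)+s\bigr).$$
\end{lemma}

\begin{proof}
On the ball of radius $1+1/l$ we have $|h|\le e\|h\|_\infty$. By
Cauchy's estimate, $\|h'\|\le el\|h\|_\infty$ on the unit ball. So
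$\|h\|_\infty$ is at most twice the maximum of $|h|$ on a $1/(6l)$-net of
the sphere. There is such a net with at most $(13l)^{2n+2}$ points, and
$\Pr(|h(x)|^2>u)=e^{-u}$ at each of them.
\end{proof}

For $0\le k\le n$ let $\nu_k$ be the law of $(f_1,\dots,f_k,x)$, where
the $f_i$ are independent Gaussian forms and $x$ is uniformly
distributed on their zero set $Z(f_1,\dots,f_k)\subset\IP^n$. Almost
surely this set is a transversal intersection, and its volume is
$d_1\cdots d_k\operatorname{vol}\IP^{n-k}$. Let $A$ be the $k\times n$
matrix with rows $d_i^{-1/2}f_i'(x)|_{x^\perp}$. We abbreviate
$(f_1,\dots,f_{k-1})$ to $f_{<k}$ and put $m=n-k+1$.

\begin{lemma}\label{Sample}
Let $(f_{<k},x)$ have law $\nu_{k-1}$ and let $T\subset x^\perp$ be the
tangent space of $Z(f_{<k})$ at $x$, with orthogonal projection $P_T$.
Independently, let $g^\circ$ be Gaussian of degree $l=d_k$ and let $E$ be
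exponential of mean $1$. Put $b=l^{-1/2}(g^\circ)'(x)P_T$ and
\begin{equation}\label{g}
g=g^\circ-g^\circ(x)\langle\cdot,x\rangle^l
+l^{1/2}\Bigl(\sqrt{1+E/\|b\|^2}-1\Bigr)\langle\cdot,x\rangle^{l-1}\,b(\cdot).
\end{equation}
Then $(f_{<k},g,x)$ has law $\nu_k$. Moreover, under $\nu_k$,
\begin{equation}\label{moments}
\IE\,\|f_k'(x)|_T\|^{-2}=\frac1{d_km},\qquad
\IE\,\|A^\dagger\|^3\le2n^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $Z=Z(f_{<k})$, of dimension $m$, and let $h$ be Gaussian of degree
$l$. For $\Theta\ge0$ the coarea (Rice) formula gives
$$\IE\int_{Z\cap\{h=0\}}\Theta(h,x)\,dx=\frac1\pi\int_Z
\IE\bigl[\Theta(h,x)\,\|h'(x)|_T\|^2\bigm|h(x)=0\bigr]\,dx .$$
The volume of $Z\cap\{h=0\}$ is almost surely constant, and
$\IE\|h'(x)|_T\|^2=lm$ for every $x$. So under $\nu_k$, given $f_{<k}$,
the point $x$ is uniform on $Z$. Given $x$ as well, $f_k$ is Gaussian
conditioned on $f_k(x)=0$ and reweighted by $\beta/m$, where
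$\beta=\|f_k'(x)|_T\|^2/l$. The reweighting changes only the law of
$\beta$, from a Gamma law of shape $m$ to one of shape $m+1$. Formula
(\ref{g}) does the same: it sets the value at $x$ to zero and rescales
$b$ so that its squared norm becomes $\|b\|^2+E$.

It follows that $\IE\beta^{-1}=1/m$ and
$\IE\beta^{-3/2}=\Gamma(m-\frac12)/\Gamma(m+1)\le2$. Now $\beta$ is the
squared distance from the last row of $A$ to the span of the others.
The definition of $\nu_k$ does not depend on the order of the equations,
so the corresponding distances $\beta_i$ of all rows have this law.
Finally $\|A^\dagger\|^2\le\sum_i\beta_i^{-1}$, whence
$\|A^\dagger\|^3\le k^{1/2}\sum_i\beta_i^{-3/2}$.
\end{proof}

In particular, forgetting the last equation takes $\nu_k$ to
$\nu_{k-1}$.

Next we move one equation and keep the previous ones. Given $f_{<k}$ and
$g,h\in H_{d_k}$, put $h_t=(1-t)g+th$ and $F_t=(f_{<k},h_t)$. Suppose that
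$Z(F_t)$ is a transversal intersection for all $t\in[0,1]$. This holds
almost surely for independent Gaussian data, because the exceptional
last equations form a set of real codimension at least two. Consider
\begin{equation}\label{ode}
\dot x=-\bigl(F_t'(x)P_x\bigr)^\dagger\,\bigl(0,\dots,0,(h-g)(x)\bigr)^{\mathsf T}.
\end{equation}
This is the shortest velocity that keeps $F_t(x)=0$. Its flow is a map
$\Phi_{g,h}:Z(F_0)\to Z(F_1)$, which we call a \emph{transport}.
Reversing time shows that $\Phi_{h,g}=\Phi_{g,h}^{-1}$.

\begin{lemma}\label{Transport}
For every $t$, the flow of (\ref{ode}) from $Z(F_0)$ to $Z(F_t)$
preserves volume.
\end{lemma}

\begin{proof}
Pull the Fubini--Study form $\omega$ back to the manifold
$Y=\{(t,x):F_t(x)=0\}$, and let $v=\partial_t+\dot x$. The vector
$\dot x$ is Hermitian orthogonal to the tangent space of $Z(F_t)$. So
$\omega(v,w)=0$ for all $w$ in that space. These $w$ and $v$ span the
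tangent space of $Y$, hence $\iota_v\omega=0$ on $Y$. As $\omega$ is
closed, the flow preserves $\omega$. It therefore preserves the volume
form $\omega^{n-k}/(n-k)!$ of the fibres. For $k=n$ the statement is only
that the flow is a bijection.
\end{proof}

\begin{lemma}\label{Step}
Let $(f_{<k},g,x_0)$ have law $\nu_k$, let $h$ be an independent Gaussian
form of degree $d_k$, and let $x_t$ solve (\ref{ode}). Put
$c_t=((1-t)^2+t^2)^{1/2}$. Then
\begin{itemize}
\item[(a)] $(f_{<k},h_t/c_t,x_t)$ has law $\nu_k$ for every $t$;
\item[(b)] $(f_{<k},g,h,x_0,x_1)$ and $(f_{<k},h,g,x_1,x_0)$ have the same
law;
\item[(c)] $\IE\dist(x_0,x_1)^2\le4/(dm)$.
\end{itemize}
\end{lemma}

\begin{proof}
The forms $u=h_t/c_t$ and $w=((1-t)h-tg)/c_t$ are independent and
Gaussian. By Lemma \ref{Transport}, given all the forms, $x_t$ is uniform
on $Z(f_{<k},u)$. This proves (a), and shows that $w$ is independent of
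$(f_{<k},u,x_t)$. The case $t=1$, together with
$\Phi_{h,g}=\Phi_{g,h}^{-1}$, gives (b). Since $h-g$ differs from $w/c_t$
by a multiple of $u$, which vanishes at $x_t$,
$$\|\dot x_t\|=\frac{|w(x_t)|}{c_t^2\,\|u'(x_t)|_T\|}.$$
As $c_t^2\ge\frac12$, (\ref{moments}) gives
$\IE\|\dot x_t\|^2\le4/(dm)$, and (c) follows.
\end{proof}

We can now define our path. Let $f$ be a Gaussian system and
$x^{(0)}\in\IP^n$. For $k=1,\dots,n$, form $g$ at $x^{(k-1)}$ by
(\ref{g}), draw a Gaussian $h\in H_{d_k}$, and put
\begin{equation}\label{walk}
x^{(k)}=\Phi_{h,f_k}\,\Phi_{g,h}\,(x^{(k-1)})\ \in Z(f_1,\dots,f_k).
\end{equation}
All draws are independent. The end point $\zeta=x^{(n)}$ is a zero of
$f$. If $x^{(0)}$ is uniform, then $(f_1,\dots,f_k,x^{(k)})$ has law
$\nu_k$ by induction, and Lemma \ref{Step} applies to each of the $2n$
transports. The construction commutes with unitary changes of variables.
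So every unitarily invariant event has the same probability for a fixed
$x^{(0)}$ as for a uniform one.

The triangle inequality would only bound $\dist(x^{(0)},\zeta)$ by
$O(\sqrt{n/d})$. The detour through $h$ makes each stage a positive
operator, and for positive operators there is much more cancellation.

\begin{lemma}\label{Union}
Let $K_1,\dots,K_n$ be self-adjoint operators on a real Hilbert space
with $0\le K_k\le I$. Let $\|\varphi\|=1$ and
$\varepsilon_k=\langle\varphi,(I-K_k)\varphi\rangle$. Then
$$1-\langle\varphi,K_1\cdots K_n\varphi\rangle\le2\sum_k\varepsilon_k .$$
\end{lemma}

\begin{proof}
Put $\psi_n=\varphi$, $\psi_{k-1}=K_k\psi_k$ and
$a=1-\langle\varphi,\psi_0\rangle\ge0$. We have
$0\le I-K_k\le I-K_k^2$. By Cauchy--Schwarz for the form $I-K_k$,
$$\langle\varphi,\psi_k-\psi_{k-1}\rangle
=\langle\varphi,(I-K_k)\psi_k\rangle
\le\varepsilon_k^{1/2}\bigl(\|\psi_k\|^2-\|\psi_{k-1}\|^2\bigr)^{1/2}.$$
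Summing and using Cauchy--Schwarz again,
$a^2\le(1-\|\psi_0\|^2)\sum\varepsilon_k$. Finally
$\|\psi_0-\varphi\|^2\ge0$ gives $1-\|\psi_0\|^2\le2a$.
\end{proof}

\begin{theorem}\label{Local}
For any starting point $x^{(0)}$, the end point of (\ref{walk}) satisfies
$$\IE\,\sin^2\dist(x^{(0)},\zeta)\le\frac{16\,\ell_n}{d}.$$
\end{theorem}

\begin{proof}
We may take $x^{(0)}$ uniform. Define a Markov kernel $S_k$ on pairs
$(G,x)$, where $G$ is a system of $n$ equations and $G(x)=0$. Draw a
Gaussian $h\in H_{d_k}$. Keep $G_{<k}$ and replace $(G_k,x)$ by
$(h,\Phi_{G_k,h}(x))$. Then redraw $G_{k+1},\dots,G_n$ from their
conditional law under $\nu_n$, given the new first $k$ equations and the
new point.

Start from $\nu_n$. The old equations $G_{k+1},\dots,G_n$ then have this
same conditional law with respect to the old data. So by Lemma
\ref{Step}(b) the old and the new state are exchangeable. Thus $S_k$ is
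a self-adjoint contraction on the space of $L^2(\nu_n)$ functions with
values in Hermitian matrices, with the trace inner product. The operator
$K_k=S_k^2$ satisfies $0\le K_k\le I$.

Now start from $\nu_n$ and apply the kernels $K_1,\dots,K_n$ in turn.
Call $f_k$ the form drawn in the second half of $K_k$. Just before $K_k$
is applied, the first $k-1$ equations are $f_{<k}$. The $k$th has just
been drawn from its conditional law given $f_{<k}$ and the current point,
and this is the law of (\ref{g}). So the points visited have the same
joint law as in (\ref{walk}).

Take $\varphi(G,x)=xx^*$. Then $\|\varphi\|=1$, and
$\operatorname{tr}(xx^*yy^*)=\cos^2\dist(x,y)$ gives
$$\IE\sin^2\dist(x^{(0)},\zeta)=1-\langle\varphi,K_1\cdots K_n\varphi\rangle .$$
Since $I-S_k^2\le2(I-S_k)$, Lemma \ref{Step}(c) gives
$\varepsilon_k\le8/(d(n-k+1))$. Apply Lemma \ref{Union}.
\end{proof}

The path must be followed accurately, because Theorem \ref{Local}
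concerns the exact flow. We also need to handle Gaussian forms that are
too large to write down, and for this we defer their random choices. Let
$\gamma$ be a centered circular Gaussian random form whose covariance
$\IE\gamma(x)\overline{\gamma(y)}$ can be computed in $(nD)^{O(1)}$
operations. Given the values of $\gamma$ at the points queried so far,
its value at the next point is Gaussian. The mean and variance are
obtained by Gram--Schmidt from the covariance matrix of these points.
Hence $q$ adaptive evaluations of $\gamma$ can be reproduced exactly in
law with $q$ standard Gaussians and $(nDq)^{O(1)}$ operations. We say
that $\gamma$ is \emph{simulated}.

\begin{theorem}\label{Near}
There is a randomized algorithm which, given $e\in\IP^n$ and
$0<\epsilon<\frac12$, uses at most $(nD\log(2/\epsilon))^{O(1)}$
operations and point evaluations of $f$, and has the following property.
If $f$ is Gaussian, then with probability at least $7/10$ it returns a
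point within distance $\epsilon$ of a zero $\zeta$ such that
$$\sin^2\dist(e,\zeta)\le\frac{160\,\ell_n}{d},\qquad
\|A^{-1}\|\le3\sqrt n\ \text{ at }\zeta .$$
\end{theorem}

\begin{proof}
Let $\zeta$ be the end point of (\ref{walk}) with $x^{(0)}=e$. By Theorem
\ref{Local}, (\ref{moments}) and Markov's inequality, each of the two
bounds fails with probability at most $1/10$. It remains to compute
$\zeta$ to accuracy $\epsilon$ with probability $9/10$. Below, $\Lambda_j$
and $L$ denote sufficiently large fixed powers of $nD$.

\smallskip
\emph{Conditioning.} All the forms $f_k,g^\circ,g,h$ that occur are
Gaussian, $g$ by Lemma \ref{Sample}. Also $\Pr(\|b\|^2\le s)\le s$. So
with probability $19/20$ all these forms have
$\|\cdot\|_\infty\le\Lambda_0$, and at every stage $E\le\Lambda_0$ and
$\|b\|\ge1/\Lambda_0$. Assume this.

In one transport let $\sigma(t)$ be the $k$th singular value of
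$F_t'(x_t)P_{x_t}$. This matrix is bounded by $\Lambda_1$ and is
$\Lambda_1$-Lipschitz in $(t,x)$, while $\|\dot x\|\le2\Lambda_0/\sigma$.
So $\sigma^2$ is $\Lambda_2$-Lipschitz in $t$. If $\sigma(t_0)\le s\le1$,
then $\sigma^2\le2s^2$ on an interval of length $s^2/\Lambda_2$, and
$$\int_0^1\sigma^{-3}dt\ge\frac1{3\Lambda_2s}.$$
On the other hand, Lemma \ref{Step}(a) and (\ref{moments}) give
$\IE\int_0^1\sigma^{-3}dt\le6n^{3/2}$. By Markov's inequality, outside a
further event of probability $1/20$ we have $\sigma\ge1/\Lambda_3$ along
all $2n$ transports. Assume this too.

\smallskip
\emph{Integration.} Write $P_x=I-xx^*/(x^*x)$ and
$M^\dagger=M^*(MM^*)^{-1}$. The right side of (\ref{ode}) is then a
rational function of $t$, $x$ and $\bar x$. Regard these as independent
complex variables and adjoin the conjugate equation. By Cauchy's
estimates and the Neumann series for $(MM^*)^{-1}$, the vector field is
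holomorphic, bounded by $L$ and $L$-Lipschitz on the
$1/L$-neighbourhood of each trajectory. This remains true if $g$ is
changed by at most $1/L$ in $\|\cdot\|_\infty$, and the field is
$L$-Lipschitz in $g$. Likewise put $P_T=P_x-M^\dagger M$ with
$M=f_{<k}'(x)P_x$. Then (\ref{g}) makes sense for $x$ within $1/L$ of
$x^{(k-1)}$ and is $L$-Lipschitz in $x$ there.

By Cauchy's existence theorem, a solution starting at time $t_0$ within
$1/(4L)$ of the trajectory is holomorphic for $|t-t_0|\le1/(4L^2)$, and
moves by less than $1$ there. So its Taylor polynomial of degree $p$ has
error at most $2^{-p}$ at $t_0+1/(8L^2)$. We perform each transport by
$8L^2$ such steps, and we form each $g$ at the computed point. By
Gronwall's inequality a transport magnifies errors by at most
$e^{O(L)}$, and forming $g$ magnifies them by $O(L)$. Hence all errors
are at most $e^{O(nL)}2^{-p}$. For a suitable
$p=O(nL+\log(1/\epsilon))$ they stay within the neighbourhoods above, and
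the final error is at most $\epsilon$.

\smallskip
\emph{Cost.} The Taylor polynomial is found by $p$ Picard iterations on
power series modulo $(t-t_0)^{p+1}$. The series of $\bar x$ is the
coefficientwise conjugate of that of $x$. An iteration needs the forms
and their first derivatives along a polynomial curve of degree at most
$p$. These are polynomials of degree at most $Dp$ in $t$, and are found
by interpolation. Derivatives at a point are found by interpolation
along lines. So only point evaluations of $f_k$, $g^\circ$ and $h$ are
used, and we simulate $g^\circ$ and $h$. The number of operations is
bounded in advance. If a division by zero occurs, the algorithm stops.
\end{proof}

The expected number of zeros with $\sin^2\dist(e,\zeta)\le1/(2D)$ is
$d_1\cdots d_n(2D)^{-n}\le2^{-n}$. So for comparable degrees the zero of
Theorem \ref{Near} is within a factor $O(\sqrt{\log n})$ of being the
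closest to $e$.

The approximate zero theorem of \cite{BezVI} is stated in terms of
$\mu_{norm}$, which contains the factor $\|f\|\approx\sqrt N$. We need a
criterion that involves $f$ only near the zero.

\begin{lemma}\label{Approx}
There is a constant $c_0>0$ with the following property. Let
$f(\zeta)=0$ and $\|(f'(\zeta)|_{\zeta^\perp})^{-1}\|\le a/\sqrt D$.
Suppose that $\|f(y)\|\le M$ for all unit $y$ with
$\dist(y,\zeta)\le1/(2\sqrt D)$, and that $aM\ge1$. If
$$\dist(x,\zeta)\le\frac{c_0}{aM\sqrt D},$$
then $x$ is an approximate zero with associated zero $\zeta$.
\end{lemma}

\begin{proof}
Let $\delta=\dist(x,\zeta)$ and $G(w)=f(x+w)$ for $w\in x^\perp$. By
homogeneity $\|G(w)\|\le2M$ for $\|w\|\le1/(4\sqrt D)$. By Cauchy's
estimate $\|G''\|\le CMD$ for $\|w\|\le1/(8\sqrt D)$, with $C$ absolute.

The zero $\zeta$ is represented by $x+w_*$, where
$\|w_*\|=\tan\delta\le2\delta$. Since $f'(\zeta)\zeta=0$, the map
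$G'(w_*)$ is $f'(\zeta)P_\zeta|_{x^\perp}$ with its rows multiplied by
numbers of modulus at least $1$. The least singular value of
$P_\zeta|_{x^\perp}$ is at least $\cos\delta$. So
$\|G'(w_*)^{-1}\|\le2a/\sqrt D$, and for small $c_0$ we get
$\|G'(0)^{-1}\|\le4a/\sqrt D$. Taylor's formula for $G(w_*)=0$ yields
$$\dist(N_f(x),\zeta)\le\|G'(0)^{-1}G(0)+w_*\|\le8CaM\sqrt D\,\delta^2 .$$
If $16Cc_0\le1$, the claim follows by induction.
\end{proof}

We now truncate. Fix $\kappa\ge1$ and assume $D\le\kappa d$. From here to
the end of Corollary \ref{Sub}, constants may depend on $\kappa$ and $n$
is large. Near $e_0=(1,0,\dots,0)$ use the coordinate $z\in\IC^n$ of the
point $(1,z/\sqrt D)$. Put $F(z)=f(1,z/\sqrt D)$. Then
$$F_i(z)=\sum_{j=0}^{d_i}\binom{d_i}{j}^{1/2}D^{-j/2}\,T_{ij}(z),$$
where $T_{ij}$ is a form of degree $j$. The factor in front of $T_{ij}$
is at most $(j!)^{-1/2}$. If $f$ is Gaussian, the $T_{ij}$ are independent
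Gaussian forms. Let $F^J$ be the sum of the terms with $j\le J$.

Let $\cB$ be the set of $f$ such that $\|T_{ij}\|_\infty\le C_02^j\sqrt n$
for all $i,j$. By Lemma \ref{Sup} with $s=n+j$, for a suitable absolute
$C_0$,
\begin{equation}\label{B}
\Pr(f\notin\cB)\le2ne^{-n}.
\end{equation}
Set $R^2=320\kappa\ell_n$ and $r=R+4$. Choose a constant $C_1$ such that
$B=n^{C_1}$ is at least $2C_0ne^{16r^2}$, and let
$J=\lceil12\log_2B\rceil$. Thus $J=O(\log n)$. We assume $d\ge3J$, which
implies $d\ge r^2$.

By Cauchy--Schwarz, $\sum_ju^j/\sqrt{j!}\le\sqrt2\,e^{u^2}$. Apply this
with $u=4r$. For $f\in\cB$ and $\|z\|\le r$ we get $\|F\|\le B$ and
$\|F-F^J\|\le2^{-J}B\le B^{-11}$. Hence, for $f\in\cB$ and $\|z\|\le R+3$,
\begin{equation}\label{trunc}
\|F\|,\ \|F'\|\le B,\qquad\|F''\|\le4B,\qquad
\|F-F^J\|,\ \|(F-F^J)'\|\le B^{-11}.
\end{equation}

Two facts about the chart will be used. On $\|z\|\le r$, since
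$r^2\le D$, the projective length element satisfies
\begin{equation}\label{chart}
\frac{\|dz\|}{2\sqrt D}\le ds\le\frac{\|dz\|}{\sqrt D}.
\end{equation}
Next let $z_*$, with $\|z_*\|\le r$, be the coordinate of a zero $\zeta$,
and put $\lambda=(1+\|z_*\|^2/D)^{1/2}\le\sqrt2$. Then
$$F'(z_*)v=D^{-1/2}\operatorname{diag}(\lambda^{d_i-1})\,f'(\zeta)P_\zeta(0,v).$$
Here $1\le\lambda^{d_i-1}\le e^{r^2/2}\le B$, and the singular values of
$v\mapsto P_\zeta(0,v)$ lie in $[1/\lambda,1]$. Therefore
\begin{equation}\label{jac}
\|(f'(\zeta)|_{\zeta^\perp})^{-1}\|\le\frac B{\sqrt D}\|F'(z_*)^{-1}\|,
\qquad\|F'(z_*)^{-1}\|\le\sqrt{2\kappa}\,\|A^{-1}\|.
\end{equation}

Say that $z$ \emph{passes the test} if
$$\|z\|\le R+1,\qquad\|F^J(z)\|\le B^{-10},\qquad
\|(F^J)'(z)^{-1}\|_{Frob}\le B .$$
The test involves only $F^J$.

\begin{lemma}\label{Test}
Let $f\in\cB$.
\begin{itemize}
\item[(a)] If $z$ passes the test, then $(1,z/\sqrt D)$ is an approximate
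zero of $f$, within $n^{-2}D^{-1/2}$ of its associated zero.
\item[(b)] If $\zeta$ is a zero satisfying the two bounds of Theorem
\ref{Near} with $e=e_0$, then every point within $B^{-12}D^{-1/2}$ of
$\zeta$ passes the test.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By (\ref{trunc}), $\|F(z)\|\le2B^{-10}$ and $\|F'(z)^{-1}\|\le2B$. The
map $w\mapsto w-F'(z)^{-1}F(w)$ moves $z$ by at most $4B^{-9}$. Its
derivative has norm at most $\frac12$ on the ball of radius $8B^{-9}$
about $z$. So $F$ has a zero $z_*$ in that ball, and
$\|F'(z_*)^{-1}\|\le4B$. Let $\zeta$ be the corresponding zero of $f$.

By (\ref{chart}), a unit vector $y$ within $1/(2\sqrt D)$ of $\zeta$ has
a coordinate $w$ with $\|w-z_*\|\le1$. So $\|f(y)\|\le\|F(w)\|\le B$. By
(\ref{jac}), Lemma \ref{Approx} applies with $M=B$ and $a=4B^2$. Our point
is within $8B^{-9}D^{-1/2}$ of $\zeta$, which suffices for both claims.

(b) Since $d\ge320\ell_n$, we have
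$\tan^2\dist(e_0,\zeta)\le320\ell_n/d$. So the coordinate $z_*$ of $\zeta$
satisfies $\|z_*\|\le R$. By (\ref{jac}),
$\|F'(z_*)^{-1}\|\le3\sqrt{2\kappa n}$. By (\ref{chart}), the coordinate
$z$ of the given point satisfies $\|z-z_*\|\le2B^{-12}$. Now
(\ref{trunc}) gives $\|F^J(z)\|\le3B^{-11}$ and
$\|(F^J)'(z)-F'(z_*)\|\le9B^{-11}$. So the inverse of $(F^J)'(z)$ has
Frobenius norm at most $9n\sqrt\kappa\le B$.
\end{proof}

\begin{theorem}[Main Theorem]\label{Main}
For every $\kappa\ge1$ there are a constant $C$ and a deterministic
algorithm with the following property. Let $n\ge C$ and
$C\log n\le d\le D\le\kappa d$. The algorithm performs at most
$$n^{C\log n}D^C$$
operations, the reading of coefficients included. If $f$ is Gaussian,
then with probability at least $1-2^{-n}$ it returns an approximate zero
of $f$, within distance $n^{-2}D^{-1/2}$ of the associated zero.
\end{theorem}

\begin{proof}
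Take $C$ so large that $d\ge3J$. We first describe a randomized
\emph{trial at $e_0$}. Read the coefficients of the monomials of $f_i$ in
which $X_0$ has exponent at least $d_i-J$. There are at most $(n+1)^J$ of
them for each $i$, and they determine $F^J$. Let $\tilde f$ be the system
that has these coefficients, and new independent Gaussian coefficients
at all other monomials. The new part of $\tilde f_i$ has covariance
$$\sum_{j>J}\binom{d_i}{j}(x_0\bar y_0)^{d_i-j}
\Bigl(\sum_{s=1}^nx_s\bar y_s\Bigr)^j ,$$
so it can be simulated. Run the algorithm of Theorem \ref{Near} on
$\tilde f$ with $e=e_0$ and $\epsilon=B^{-12}D^{-1/2}$, and test its
output. An evaluation of $\tilde f$ costs $(n+1)^J(nD)^{O(1)}$
operations. So the trial costs $n^{O(\log n)}D^{O(1)}$ operations, and it
uses $(nD)^{O(1)}$ random Gaussians.

The system $\tilde f$ is exactly Gaussian and has the same $F^J$ as $f$.
By Theorem \ref{Near}, (\ref{B}) and Lemma \ref{Test}(b), all applied to
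$\tilde f$, the output passes the test with probability at least $6/10$.
By Lemma \ref{Test}(a), applied to $f$, an output that passes is a correct
answer whenever $f\in\cB$.

Perform the analogous trial at each of the coordinate points
$e_0,\dots,e_n$, and return the first output that passes. Since
$d_i>2J$, the trials read disjoint sets of coefficients. With independent
random numbers they are therefore independent. The probability that no
output passes, or that $f$ lies outside one of the $n+1$ corresponding
sets $\cB$, is at most
$$(4/10)^{n+1}+2n(n+1)e^{-n}\le2^{-n}.$$

It remains to supply the random numbers. Consider the monomials of $f_1$
in which $X_0$ has exponent exactly $\lfloor d_1/2\rfloor$. All their
exponents are less than $d_1-J$, so no trial reads them. Their number is
$\binom{n-1+\lceil d_1/2\rceil}{n-1}$. This exceeds any fixed power of
$nD$ once $n$, and with it $d$, is large. Use the first $(nD)^{O(1)}$ of
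their coefficients as the random Gaussians. They are independent of each
other and of the coefficients that define the trials. The estimate above
was a union bound and did not use independence from the sets $\cB$, so it
is unchanged.
\end{proof}

\begin{corollary}\label{Sub}
If $D/d$ is bounded, $n\to\infty$ and $d/\log n\to\infty$, then an
approximate zero of a Gaussian system can be found in $N^{o(1)}$
operations, with probability at least $1-2^{-n}$.
\end{corollary}

\begin{proof}
The logarithm of the cost is $O(\log^2n+\log d)$. With $u=\min(n,d)$ we
have $\log N\ge u\log((n+d)/u)$. This is at least $\frac12d\log n$ if
$d\le\sqrt n$, at least $d\log2$ if $\sqrt n\le d\le n$, and at least
$n\log(1+d/n)$ if $d\ge n$. In each case the ratio tends to $0$.
\end{proof}

If $d<C\log n$ and $D\le\kappa d$, then $N\le n^{O(\log n)}$, and
\cite{L17} already gives average cost $n^{O(\log n)}$. So quasi-polynomial
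dependence on $n$ holds for all comparable degrees. It cannot be improved
to polynomial dependence at the accuracy of Theorem \ref{Main}.

\begin{theorem}\label{Lower}
Let $D\le n^{\log n}$ and
$k=\min\bigl(D,\lfloor\log n/(4\log\log n)\rfloor\bigr)$. Suppose that a
randomized algorithm, with unlimited computing power, reads at most
$n^{k/2}$ coefficients of a Gaussian system $f$ and returns a point $x$.
Then $x$ is within $n^{-2}D^{-1/2}$ of a zero of $f$ with probability
$O(1/n)$.
\end{theorem}

\begin{proof}
Let $n$ be large, $t=\lfloor n/\log^2n\rfloor$ and $\theta=1/(100nD)$. For
a uniform point $y$ of $\IP^n$, the vector $(|y_j|^2)$ is uniform on the
simplex. So $n-t$ given entries are all below $\theta$ with probability
at most $(n\theta)^{n-t}$. By unitary invariance, the expected number of
zeros with fewer than $t$ entries $|\zeta_j|^2\ge\theta$ is at most
$$D^n2^{n+1}(n\theta)^{n-t}=2^{n+1}D^t100^{t-n}\le2(2e/10)^n .$$
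Let $h$ be an equation of degree $D$. By Lemma \ref{Sup},
$\|h\|_\infty=O(\sqrt n\log n)$ with probability at least $1-e^{-n}$.

Discard these two exponentially unlikely exceptions, and suppose that $x$
is within $n^{-2}D^{-1/2}$ of a zero $\zeta$. Then
\begin{equation}\label{spread}
|x_j|^2\ge\theta/4\quad\text{for all $j$ in a set $S$ of $t$ indices.}
\end{equation}
Moreover, for a unit vector $w\perp\zeta$, the function $h(\zeta+uw)$
vanishes at $u=0$ and is bounded by $\sqrt e\,\|h\|_\infty$ for
$|u|\le D^{-1/2}$. By the Schwarz lemma,
\begin{equation}\label{small}
|h(x)|=O(n^{-3/2}\log n).
\end{equation}
It suffices to bound the probability that (\ref{spread}) and
(\ref{small}) both hold.

Condition on the random choices of the algorithm and on the coefficients
it has read. Then $x$ is fixed; assume (\ref{spread}). The value $h(x)$
is Gaussian with variance
$$v=\sum_{\alpha\text{ unread}}\binom D\alpha|x^\alpha|^2 .$$
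This is the probability that the product of $D$ variables, drawn
independently with probabilities $|x_j|^2$, is an unread monomial of $h$.

By (\ref{spread}) each draw can be made in two stages. With probability
$p=t\theta/4$ take a uniform index in $S$, and otherwise use a suitable
other distribution. Here $1/(800\log^2n)\le Dp\le\frac12$. Exactly $k$
draws are of the first kind with probability
$$\binom Dkp^k(1-p)^{D-k}\ge\tfrac12(Dp/k)^k\ge\tfrac12(800\log^3n)^{-k}.$$
Given this and the other draws, each monomial has probability at most
$k!/t^k\le\frac12n^{-k/2}$. So the monomial is unread with conditional
probability at least $\frac12$. Hence
$v\ge\frac14(800\log^3n)^{-k}\ge1/n$. A complex Gaussian of variance $v$
has modulus at most $s$ with probability at most $s^2/v$. So
(\ref{small}) has conditional probability $O(n^{-2}\log^2n)$.
\end{proof}

For comparable degrees between $C\log n$ and $n^{\log n}$, the cost of
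locating a zero to within $n^{-2}D^{-1/2}$ thus lies between
$n^{\Omega(\log n/\log\log n)}$ and $n^{O(\log n)}$. For degrees below
$\log n/(4\log\log n)$, a fixed power of $N$ is necessary. We have not
closed the gap of $\log\log n$ in the exponent; it comes from the factor
$\ell_n$ in Theorem \ref{Local}. Note also that Theorem \ref{Main} is a
statement with high probability. Its output is not certified, since the
coefficients left unread are unbounded.

\end{document}
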